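# The collapse transition of the interacting self-avoiding walk on the square lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the self-avoiding walk on $\mathbb Z^2$ with a reward $e^\beta$ for each nearest-neighbour contact. We prove that its free energy exists for every $\beta\ge0$ and equals that of polygons. For large $\beta$ the walk is a globule: its diameter is of order $\sqrt n$, and a positive minimum force is needed to stretch it. For small $\beta>0$, every positive force stretches it. Thus collapse sets in at a positive, finite temperature.

## 1. Introduction

A *walk* is a nearest-neighbour self-avoiding walk on $\mathbb Z^2$, and $X_i$ is the abscissa of its $i$th vertex. An $n$-step walk from the origin is a *bridge* if $0<X_i\le X_n$ for all $i\ge1$. A *contact* is a pair of adjacent vertices of a walk or polygon $\omega$ that are not joined by one of its edges. Let $m(\omega)$ be the number of contacts.

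Fix $\beta\ge0$. Let $c_n$, $b_n$ and $p_n$ be the sums of $e^{\beta m(\omega)}$ over $n$-step walks from the origin, bridges, and polygons up to translation, respectively. Let $\mathbb P_n(\omega)=e^{\beta m(\omega)}/c_n$. This is the interacting self-avoiding walk (ISAW), the standard lattice model of a polymer in a poor solvent.

The usual concatenation of polygons [11, §3.2] loses no contacts. Hence, for even lengths,
$$p_np_k\le p_{n+k},\qquad \kappa:=\lim n^{-1}\log p_n\ \text{ exists},\qquad p_n\le e^{\kappa n}.\tag{1}$$
The *critical force* is
$$f_c(\beta)=\sup\{f\ge0:\ n^{-1}\log\mathbb E_ne^{fX_n}\to0\}.$$

### Previous results

The existence of the ISAW free energy and of a collapse transition are long-standing open problems; see [3, §2.3], [5] and [13].

- Tesi, Janse van Rensburg, Orlandini and Whittington [14] proved that the free energy exists for polygons at all $\beta$, and for walks at $\beta\le0$.
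- For weak attraction, Ueltschi [15] proved its existence for certain infinite-range step distributions. Hammond and Helmuth [7] treated bounded steps, with a weak reward for adjacent parallel edges.
- Collapse is proved for partially directed walks [2, 4] and prudent walks [13].
- Beaton [1] proved that the critical force vanishes at $\beta=0$.
- Owczarek, Prellberg and Brak [12] predicted a surface term of order $\sqrt n$ in the collapsed phase.

### New results

**Theorem 1 (free energy).** For every $\beta\ge0$, $n^{-1}\log c_n\to\kappa$. Moreover, $c_n\le\exp(\kappa n+O_\beta(n^{2/3}\log n))$.

**Theorem 2 (weak attraction).** There is $\beta_0>0$ such that, for $0\le\beta\le\beta_0$,
$$\sum_n b_ne^{-\kappa n}=\infty,\qquad\text{and}\qquad \liminf_n n^{-1}\log \mathbb E_ne^{fX_n}>0\quad\text{for all }f>0.$$

**Theorem 3 (collapse).** There are absolute constants $\beta_1,n_0,c,C>0$ such that the following hold for $\beta\ge\beta_1$ and $n\ge n_0$.

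1. $\mathbb P_n(\operatorname{diam}\omega\ge t)\le e^{-c\beta t}$ for all $t\ge C\sqrt n$.
2. Both $b_n$ and (for even $n$) $p_n$ lie between $e^{\kappa n-C\beta\sqrt n}$ and $e^{\kappa n-c\beta\sqrt n}$.
3. $|\log c_n-\kappa n|\le C\beta\sqrt n$.

Every $n$-step walk has diameter at least $\sqrt n-1$, so part 1 gives the exact order of the diameter. It also gives $1\le\mathbb E_ne^{fX_n}\le e^{O(\sqrt n)}$ for $0\le f<c\beta$, where the lower bound is by symmetry.

**Corollary (transition).** We have $f_c=0$ on $[0,\beta_0]$ and $f_c(\beta)\ge c\beta$ on $[\beta_1,\infty)$. Hence $\inf\{\beta\ge 0:f_c(\beta)>0\}$ is positive and finite.

Parts 1 and 2 of Theorem 3 both fail for $\beta\le\beta_0$. We do not prove that the transition point is unique, that the zero-force free energy $\kappa$ is non-analytic, or that the typical diameter is much larger than $\sqrt n$ for small $\beta$.

### Method

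Madras [10] showed that weak attraction to a wall does not adsorb a polymer. He expanded the Boltzmann weight into *marks* on contacts, and turned each mark into a decodable excursion into the forbidden region. We prove Theorem 2 in this way, with the rest of the walk playing the role of the wall. One of our three surgeries is the flip of [7], where a similar comparison of energy and entropy is made.

Theorems 1 and 3 also bound a weighted family by embedding it decodably in an ensemble of known growth rate, but they need new constructions. For Theorem 3 we insert a globule into a dense melt. The main point is that the seam costs strictly less than the surface that disappears.

**Conventions.** Distances are in $\ell^\infty$. "Adjacent" and "connected" refer to nearest neighbours. For finite $V\subset\mathbb Z^2$, let $\partial V$ be the set of edges with exactly one end in $V$, and let $P(V)=|\partial V|$. Put $\Lambda_r=[1,r]^2$. The letters $C,c$ denote absolute positive constants that may change from line to line.

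## 2. Weak attraction

Let $x\in[\frac14,1]$ and $W(\omega)=x^{|\omega|}e^{\beta m(\omega)}$.

**Lemma 4.** There are absolute constants $A,\beta_0>0$ such that the following holds for $\beta\le\beta_0$. Let $\Sigma$ be a union of consecutive columns, possibly infinitely many, and let $\phi$ be a walk in $\Sigma$ starting at $u$. Let $\mathcal C$ be the set of walks from a given site $v$ to $u$ whose vertices after the first lie in $\Sigma$. Then
$$\sum_{\omega\in\mathcal C:\ \omega\cap\phi=\{u\}}W(\omega\phi)\le A\,W(\phi)\sum_{\omega\in\mathcal C}W(\omega).$$

*Proof.* Suppose there are $k$ contacts between $\omega\setminus\{u\}$ and $\phi\setminus\{u\}$. Discard those within distance 5 of an endpoint of either walk. From the rest choose a maximal set $S=S(\omega)$ with mutual distances greater than 10. Then $k\le C(|S|+1)$. With $t=e^{C\beta}-1$,
$$W(\omega\phi)\le e^{C\beta}W(\phi)W(\omega)\sum_{M\subset S}t^{|M|}.$$
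Call the contacts in $M$ marked.

Consider a marked contact with $a\in\omega$ and $y\in\phi$. One edge of $\omega$ at $a$ is perpendicular to $ay$. Choose local coordinates with $a=(0,0)$ and $y=(1,0)$, and with that edge leading to $a'=(0,1)$. Put $y'=(1,1)$.

- If $y'\notin\omega$, replace $a,a'$ by $a,y,y',a'$.
- If $a'y'$ is an edge of $\omega$, replace $a,a',y'$ by $a,y,y'$.
- Otherwise the two edges of $\omega$ at $y'$ go up and right. Since $a,y'\notin\phi$, we have $(2,0)\in\phi$. Replace $y',(2,1)$ by $y',y,(2,0),(2,1)$.

Doing this at every mark gives a self-avoiding walk $\omega'$. Each new vertex lies in $\phi$, except possibly $y'$ in the first case, and $y'$ shares a column with $y$ or $a'$. Thus $\omega'\in\mathcal C$.

If $|M|=j$ and $\beta\le1$, then $W(\omega)\le C^jW(\omega')$. The set $(\omega'\cap\phi)\setminus\{u\}$ has at most $2j$ sites, and all marks and changes lie within distance 2 of it. So $\omega'$ has at most $C^j$ preimages with $j$ marks. The required sum is therefore at most
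$$e^{C\beta}W(\phi)\sum_{j\ge0}(Ct)^j\sum_{\omega'\in\mathcal C}W(\omega').$$
Choose $\beta_0$ so that $Ct\le\frac12$. ∎

*Proof of Theorem 2, given Theorem 1.* Take $\beta_0\le\log\frac43$. Then $x=e^{-\kappa}$ lies in $[\frac14,1]$, and it is the radius of convergence of the series $\chi=\sum c_nx^n$.

Cut a walk into $k+1$ possibly trivial pieces and apply Lemma 4 $k$ times. This gives
$$\sum_n\binom{n+k}{k}c_nx^n\le A^k\chi^{k+1}.$$
Suppose $\chi<\infty$. Multiplying by $t^k$ and summing over $k$ gives $\sum_nc_nx^n(1-t)^{-n-1}<\infty$ for small $t>0$, which is impossible. Hence $\chi=\infty$.

Next we use the Hammersley–Welsh decomposition [6]. A *half-plane walk* has $X_i>0$ for all $i\geq1$, and its *span* is $\max_iX_i$. Let $H_s$ and $B_s$ be the total $W$-weights of half-plane walks and of bridges of span $s$, with $H_0=1$.

Cut a half-plane walk at its last rightmost vertex. The first part is a bridge, and the second is a reflected half-plane walk of smaller span. Lemma 4 with $\Sigma=[1,s]\times\mathbb Z$ gives $H_s\le AB_s\sum_{s'<s}H_{s'}$. Therefore
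$$H:=\sum_sH_s\le\prod_{s\ge1}(1+AB_s).$$
Now cut an arbitrary walk at its last leftmost vertex, and take $\Sigma$ to be a half-plane. The first part, reversed and with one step prepended, is a half-plane walk. This gives $\chi\le AH^2/x$. Hence $\sum_sB_s=\infty$, which is the first claim.

Let $f>0$. Then $B_se^{fs}>1$ for some $s\geq 1$, and this remains true with $x$ replaced by some $x'<x$. Let $b_n(f)$ be the sum of $e^{\beta m+fX_n}$ over $n$-step bridges. Concatenating bridges of span $s$ shows that $\sum_n b_n(f)(x')^n=\infty$. Since $b_n(f)$ is supermultiplicative, $\lim n^{-1}\log b_n(f)\ge-\log x'>\kappa$. ∎

## 3. Rewiring

We identify subgraphs of $\mathbb Z^2$ with their edge sets. Sites of degree zero are *vacant*, and the others are *occupied*. A graph is *even* if all its degrees are even.

In a graph with degrees at most 2, a *switch* is a pair of its edges forming opposite sides of a unit square. A finite family of components is *linked* if it is connected by pairwise edge-disjoint switches.

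Suppose a switch joins two different components, one of which is a cycle. Replacing it by the other two sides of the square merges the components and preserves the other switches. Repeating this gives the following.

**Switching rule.** A linked family of cycles can be merged into one cycle. If a linked family contains a path, all its cycles can be absorbed into paths. The set of occupied sites does not change.

Let $Q$ be a rectangle with a prescribed set of *ports*, which are edges of $\partial Q$. A *filling* consists of the ports and some edges inside $Q$, such that every site of $Q$ has degree 0 or 2. Its components are called *strands*.

**Lemma 5 (closing).** Every acyclic filling of $Q$ extends, without any change at the sites of $Q$, to a polygon in the 2-neighbourhood of $Q$ that visits every site at distance 2 from $Q$.

*Proof.* Let $\gamma_i$ be the cycle of sites at distance $i$ from $Q$. The ports end at an even number of distinct sites of $\gamma_1$. Add alternate arcs of $\gamma_1$ between these sites, and add all of $\gamma_2$. Each arc has a switch with $\gamma_2$. Apply the switching rule. ∎

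**Lemma 6 (corners).** Let $w\ge10$. Give $\Lambda_w$ an even number of ports, as follows. On its left and bottom sides the ports are those of an even graph $F$. On its other two sides they have positions in $[4,w-3]$.

Then there is a filling whose strands are all linked, except possibly one *short strand*. A short strand is a subgraph of $F$, and inside $\Lambda_w$ it consists of the site $(1,1)$ and at most one edge.

*Proof.* Let $\gamma_1$ and $\gamma_2$ be the boundary cycles of $[1,w]^2$ and $[2,w-1]^2$. Use all of $\gamma_2$, and pair the ports by alternate arcs of $\gamma_1$. Choose between the two pairings as follows.

- If $(1,1)$ has two ports, pair them with each other.
- If it has one port, start its arc along the other edge of $F$ at $(1,1)$.
- If it has no port, avoid $(1,1)$.

Every edge of $\gamma_1$ that is not incident to a corner has its own parallel edge on $\gamma_2$. An arc with no such edge is either a short strand, the edge $(1,w-1)(1,w)$, or the mirror image of that edge in the diagonal.

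In the second case $(2,w)$ and $(3,w)$ are vacant. Reroute the edge $(2,w-1)(3,w-1)$ of $\gamma_2$ through them, which creates the required switch. The third case is symmetric. ∎

We shall also use a **parity rule**. Suppose a cyclic chain of rectangles has an even total number of external ports. Going round the chain, we can put one or two ports between each consecutive pair so that every rectangle has an even number of ports.

**Lemma 7 (repair).** Let $F$ be even, let $Q$ be a $20\times20$ square, and let $Q^\circ$ be its central $18\times18$ square. Each of the following can be achieved by changing only edges inside $Q$.

(a) Every site of $Q$ has degree 0 or 2.

(b) If $F$ is a finite disjoint union of polygons, two of which meet $Q^\circ$, it becomes a disjoint union of fewer polygons.

(c) If $F$ is a disjoint union of bi-infinite paths and one polygon, and both the polygon and some path meet $Q^\circ$, it becomes a disjoint union of bi-infinite paths.

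*Proof.* Apply the parity rule to the four quadrants, placing the new ports at positions 5 and 6. Then apply Lemma 6. This proves (a), and all strands other than short ones are linked.

In (b) and (c), every new component either contains a linked strand or is an unchanged component of $F$ that avoids $Q^\circ$. In (c), some linked strand is attached to an infinite ray. The switching rule finishes the proof. ∎

The next lemma is needed only for Theorem 3, where its coefficient $\frac12$ is essential. For $S\subset[1,\ell]$ put $q(S)=\sum_{i\in S}(-1)^i$.

**Lemma 8 (cells).** Let $\ell\ge8$ be even, and let $w$ be a sufficiently large multiple of $\ell$. Give $[1,\ell]\times[1,w]$ an even number of ports: bottom ports in a set $S$ of columns, top ports in a set $T$ of columns, and any side ports at the heights $4\ell+4$ and $8\ell+8$.

Then there is a filling with all strands linked and at most $\frac12|q(S)-q(T)|+C_0$ vacant sites, where $C_0$ is absolute.

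*Proof.* Cut the rectangle into *bands* of two rows. The *profile* between two bands is the set of columns in which strands cross. It is *guarded* if it contains $1$ and $\ell$.

*Moves.* In a $k\times2$ rectangle, a zigzag joins either site of the first column to either site of the last. It misses no site if its ends have opposite chessboard colours, and one site otherwise. This gives three moves in a band:

- a *cap* joins two strands entering from below;
- a *cup* creates two strands leaving above;
- a *slide* moves a strand to another column.

Caps and cups between columns of opposite parity leave no vacancy. Neither do slides between columns of equal parity. Every other move leaves one vacancy.

A *finger* runs along the lower row of a band, steps up along its *tip*, and returns along the upper row to its starting column. It may have length zero.

From a guarded profile we can perform any one move on an interval in $[2,\ell-1]$ that contains no other strand. The strands on its left send fingers to the right, and those on its right send fingers to the left. These fingers fill the rest of the band.

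Using only fingers, we can also fill a band so that any chosen pair of consecutive strands have adjacent tips. A *comb* consists of $\ell$ such bands, with each consecutive pair chosen at least once. A comb preserves a guarded profile, has no vacancy, and links all its strands.

*Guarding.* One band turns any profile $x_1<\dots<x_k$ into a guarded one. It changes at most four columns of the profile and leaves at most two vacancies.

- If $k\ge2$, the last strand slides to $\ell$ and the others send fingers to the right. After its finger, the first strand continues by a zigzag to column 1.
- If $k=1$, assume by symmetry that $x_1\le\ell/2$. Slide it to 1 and put a cup on $x_1+1,\ell$.
- If $k=0$, put a cup on $1,\ell$.

*Construction.* Put a comb after each band mentioned below. First guard $S$. Then do the following twice. Use a band with a cup on $2,3$ if the profile is $\{1,\ell\}$, and a band of fingers otherwise. At the top of the ensuing comb, let the strands in columns $1$ and $\ell$ leave through the side ports, where these are present. At least one strand continues upwards. Guard again. This serves the side ports at the stated heights.

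Guard $T$ from above. We now have guarded profiles $S',T'$ with $q(S')\equiv q(T')\pmod2$ and
$$|q(S')-q(S)|+|q(T')-q(T)|\le C.$$
Cap consecutive inner strands of opposite parity for as long as possible. This leaves $|q(S')|$ inner strands, all of one parity. Do the same to $T'$ from above.

If $q(S')q(T')\ge0$, cap pairs in the larger family until the sizes agree, and then match the profiles by slides of length two. Otherwise cap both families down to at most one strand, and use at most one slide. In both cases this costs at most $\frac12|q(S')-q(T')|$ vacancies.

The number of bands used is bounded in terms of $\ell$. Pad with bands of fingers to reach height $w$. Every strand passes through a comb, and consecutive combs share a strand, so the filling is linked. ∎

## 4. Proof of Theorem 1

Deleting one or two consecutive edges from a polygon gives $\liminf n^{-1}\log c_n\ge\kappa$. For the upper bound we join two walks into polygons. Constants in this section may depend on $\beta$.

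Choose $y$ so that the $n$-step walks from $0$ to $y$ have total weight at least $c_n/(2n+1)^2$. Put $r=\lceil n^{2/3}\rceil$. For two such walks $\omega,\omega'$, averaging gives $v\in\Lambda_r$ such that $\omega$ and $\omega'+v$ share at most $(n+1)^2/r^2=O(r)$ sites.

Let $\gamma$ be a shortest path from $0$ to $v$. The sum modulo 2 of $\omega$, $\omega'+v$, $\gamma$ and $\gamma+y$ is an even graph with $O(r)$ sites of degree 4. Remove these by Lemma 7(a). The result differs from $\omega\cup(\omega'+v)$ in $O(r)$ edges, so it consists of $O(r)$ polygons. Apply Lemma 7(b) for as long as two polygons have adjacent vertices. This happens $O(r)$ times.

We obtain $O(r)$ polygons with no mutual contacts, lying in a box of side $O(n)$. Their total length is $2n+O(r)$, and they have at least $m(\omega)+m(\omega')-O(r)$ contacts.

The pair $(\omega,\omega')$ can be recovered from this family, given $v$, the $O(r)$ changed edges, and the edges of each walk at their common sites. So the map is at most $n^{O(r)}$-to-one. Sum over the lengths and positions of the polygons and use (1). This gives $c_n^2\le n^{O(r)}e^{2\kappa n}$. ∎

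## 5. The melt

Put $J=\beta/2$, and write $P(\omega)$ for the perimeter of the vertex set of $\omega$. Counting degrees gives, for $n$ steps,
$$P(\omega)=2n-2m(\omega)\ \text{ for polygons},\qquad P(\omega)=2n+4-2m(\omega)\ \text{ for walks}.\tag{2}$$
So the attraction amounts to a cost $J$ per boundary edge. We must show that entropy cannot cancel this cost.

### 5.1 Definitions

Let $\Omega$ be the set of subgraphs of $\mathbb Z^2$ all of whose components are bi-infinite paths. The empty graph is included. The *state* of a site is its set of incident edges, and it has seven possible values. Let $\Omega_V$ be the set of restrictions of these states to a finite set $V$. Every acyclic filling of a rectangle $Q$ belongs to $\Omega_Q$, since its ports can be extended to straight rays.

A *disagreement* is a lattice edge joining an occupied site to a vacant one. Suppose $\omega\in\Omega_V$ has $N$ occupied sites and $D$ disagreements inside $V$. Put
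$$\operatorname{wt}(\omega)=z^Ne^{-JD},\qquad Z(V)=\sum_{\omega\in\Omega_V}\operatorname{wt}(\omega).$$
Let $Y(V)$ be the same sum restricted to configurations in which every site of $V$ adjacent to $V^c$ is occupied.

For a probability law $\nu$ on $\Omega$, put
$$\mathcal F_V(\nu)=H(\omega|_V)+E_\nu\log\operatorname{wt}(\omega|_V),$$
where $H$ is now Shannon entropy. We use Gibbs' inequality $\log\sum_\omega a_\omega\ge H(\nu)+E_\nu\log a_\omega$, in which equality holds when $\nu\propto a$.

The function $Z$ is submultiplicative over disjoint sets. So, with $\lambda=\log z$, the *pressure*
$$\psi(\lambda,J)=\lim_r r^{-2}\log Z(\Lambda_r)=\inf_r r^{-2}\log Z(\Lambda_r)\ge0$$
exists. Likewise $s=\lim r^{-2}\log g_r$ exists, where $g_r$ counts the fully occupied elements of $\Omega_{\Lambda_r}$.

We have $0<s\le\log7$. For the lower bound, cover an even square by disjoint 4-cycles. Switch each one, except the bottom left, with its left or lower neighbour, and open the resulting polygon at a fixed boundary edge. This gives $g_r\ge2^{(r/2-1)^2}$.

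For every $r$,
$$(s+\lambda)_+\le\psi(\lambda,J)\le r^{-2}\log\left(1+z^{r^2}g_r+(7\max(1,z))^{r^2}e^{-J}\right).$$
Hence
$$\psi(\lambda,J)\to(s+\lambda)_+\quad\text{as }J\to\infty,\text{ uniformly in }\lambda.\tag{3}$$

**Parameters.** Put $\alpha=s/2$ and $\delta=\alpha/1000$. Choose an integer $u$ so large that
$$2+2g_ue^{-su^2}+2^{u+3}e^{-\alpha u^2}\le e^{\delta u^2},\tag{4}$$
and put $\theta=1/(16u^2)$. Then choose, in this order:

1. a large multiple $\ell$ of $1/\theta$;
2. a small $\eta>0$;
3. $w$ as in Lemma 8;
4. a large multiple $L$ of $w$;
5. a large integer $K$.

Finally let $J$ be large. The constants $C$ do not depend on these parameters. We write $o_J(1)$ for a quantity that tends to zero as $J\to\infty$ with the other parameters fixed.

### 5.2 A dense reference state

For a square $\Lambda$, choose $z_\Lambda$ so that the law $\mu_\Lambda\propto\operatorname{wt}$ on $\Omega_\Lambda$ has mean vacancy density $\eta$. The function $|\Lambda|^{-1}\log Z(\Lambda)$ is convex in $\lambda$ and lies between $\lambda_+$ and $\lambda_++\log7$. So $\log z_\Lambda$ stays bounded as $\Lambda$ grows.

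Pass to a sequence of growing squares along which $z_\Lambda$ converges to some $z$, and along which $\mu_\Lambda$, seen from a uniformly chosen site, converges to a law $\mu$. This law is invariant under all lattice symmetries and has vacancy density $\eta$.

**From now on $z$ has this value, and $\psi=\psi(\log z,J)$.** Replacing $z_\Lambda$ by $z$ changes weights in $\Lambda$ by a factor $e^{o(|\Lambda|)}$.

The number $1-\eta$ is a subgradient of $\psi(\cdot,J)$ at $\log z$. By (3), $z\to e^{-s}$ as $J\to\infty$, so we may assume $\frac18<z<1$. Jensen's inequality applied to $e^{JD/2}$, together with (3), gives
$$\limsup_\Lambda\frac{J\,E_{\mu_\Lambda}D}{|\Lambda|}\le2\big(\psi(\log z,J/2)-\psi\big)=o_J(1).\tag{5}$$
We shall prove in Section 7 that $\psi=0$.

### 5.3 Frozen regions are rare

Call a $u\times u$ square *rigid* if it is fully occupied and, in one of the two lattice directions, the edges meeting it are present exactly according to a chessboard pattern. Each site then has exactly one edge in the other direction. So there are at most $4\cdot2^u$ rigid configurations.

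Let $\operatorname{Rig}(W)$ count the rigid squares contained in $W$, and let $\operatorname{Vac}(W)$ count the vacant sites of $W$. Then
$$\sum_{\omega\in\Omega_W}\operatorname{wt}(\omega)\,e^{\alpha\operatorname{Rig}(W)}\le\exp\big(\delta|W|+2u^2P(W)\big).\tag{6}$$
To see this, use convexity to bound $e^{\alpha\operatorname{Rig}}$ by an average over the $u^2$ grid tilings, in each of which a rigid tile is rewarded by $e^{\alpha u^2}$. For large $J$, the sum over one tile is at most the left side of (4). At most $u^2P(W)$ sites of $W$ lie in incomplete tiles, and each contributes a factor at most 7.

A *gate* is a row of $\ell$ consecutive vertical edges, or a column of $\ell$ consecutive horizontal edges. Its present edges form a set $S\subset[1,\ell]$, and its *flux* is $q(S)$. Always $|q(S)|\le\ell/2$. The gate is *frozen* if $|q(S)|>(1-\theta)\ell/2$. Its *box* is the rectangle of sites of length $\ell$ and depth $k=\theta\ell$ directly above it, or directly to its right.

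*If a gate is frozen and its box is fully occupied, then at least half of the $u\times u$ squares in the box are rigid.*

Indeed, let $q_0,\dots,q_k$ be the fluxes of the successive parallel gates across the box. The alternating sum of the degrees along a row gives $|q_{j-1}+q_j|\le1$. (This is the usual conservation law of the six-vertex model.) So each of these gates differs from one fixed chessboard pattern in at most $\theta\ell/2+k\le2\theta\ell$ edges.

Each wrong edge meets at most $2u^2$ squares. Thus at most $4u^2\theta\ell(k+1)=\ell(k+1)/4$ squares are not rigid. For large $\ell$, the box contains at least $\ell(k+1)/2$ squares. This proves the assertion.

Double counting over the two orientations now gives
$$\#\{\text{frozen gates with box in }W\}\le4\operatorname{Rig}(W)+2\ell^2\operatorname{Vac}(W).\tag{7}$$
By (6), Jensen's inequality and $Z(\Lambda)\ge1$, a given square is rigid with $\mu$-probability at most $\delta/\alpha$. Hence
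$$\mu(\text{a given gate is frozen})\le2\delta/\alpha+\ell^2\eta\le\tfrac12.\tag{8}$$

### 5.4 Vacant squares

**Lemma 9.** Let $\pi_r=\mu(\Lambda_r\text{ is vacant})$. Then $\psi r\pi_r\le C(1+\eta J)$ for all $r\geq 1$.

*Proof.* Assume $\psi>0$. Tile $\Lambda$ by translates of $\Lambda_r$, and reward each vacant tile by $e^{\psi r^2}\le Z(\Lambda_r)$. Jensen's inequality, averaged over the tilings, gives in the limit
$$\pi_r\psi r^2\le\log(2Z(\Lambda_r))-\psi r^2=o(r^2).$$
Thus $\pi_r\to0$.

Now let $j\ge5$, and suppose that $\Lambda_j$ is vacant but $\Lambda_{j+1}$ is not. Take any configuration in the central square of side $j-4$, and close it into a polygon by Lemma 5. This polygon comes within distance 1 of a path. Absorb it by Lemma 7(c).

The operation loses a factor at most $e^{CJj}$ in weight and is at most $Cj$-to-one. Apply it under $\mu_\Lambda$, to all translates away from $\partial\Lambda$, and pass to the limit. Since $Z(\Lambda_{j-4})\ge e^{\psi(j-4)^2}$ and $\psi\le\log7$, we get
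$$\pi_j-\pi_{j+1}\le e^{-\psi j^2+C'Jj}$$
with $C'$ absolute.

If $\psi r\ge2C'J$, summing over $j\ge r$ gives $\pi_r\le Ce^{-\psi r}$. Otherwise use $\pi_r\le\eta$. ∎

### 5.5 Erosion

A *hole* of $V$ is a finite component of $V^c$, where for this purpose diagonal neighbours also count as connected. Put $V^{(t)}=\{x:\operatorname{dist}(x,V^c)>t\}$.

**Lemma 10.** If $V$ has $h$ holes, then $P(V^{(t)})\le P(V)+8th$. Also $|V\setminus V^{(1)}|\le6P(V)$.

*Proof.* Suppose $V$ contains $v$ sites, $e$ edges and $f$ unit squares. Put $V'=\{x:x+\{0,1\}^2\subset V\}$. Then $P(V')$ counts the edges that lie in exactly one of the $f$ squares. Euler's formula gives $v-e+f\ge-h$, so
$$P(V')\le2e-4f=P(V)-4(v-e+f)\le P(V)+4h.$$
The set $V'$ has at most $h$ holes, and $2t$ iterations give a translate of $V^{(t)}$.

For the second claim, every site of $V\setminus V^{(1)}$ lies in a unit square that contains an edge of $\partial V$. ∎

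## 6. Inserting a region into the melt

Let $U$ be a connected finite union of blocks of an $L\times L$ grid, and let $I=U^{(w)}$.

The *corridor* $U\setminus I$ consists of the $w\times w$ grid blocks of $U$ that touch $U^c$. These blocks form disjoint cyclic chains, one along each hole and one along the exterior. Each block is of one of two types:

- a *straight* block has $I$ and $U^c$ on opposite sides;
- a *corner* block has two adjacent sides that both face $I$ or both face $U^c$.

Divide each straight block into *cells* of size $\ell\times w$, each running from an *inner gate* in $\partial I$ to an *outer gate* in $\partial U$. There are at most $P(U)/\ell$ cells and at most $P(U)/L$ corner blocks.

Let $\operatorname{Fr}$ count the frozen inner gates. Let $\operatorname{Va}$ count the edges of inner gates whose end in $I$ is vacant.

**Proposition 11.** Let $\nu$ be a finitely supported law on $\Omega$ under which every hole of $U$ almost surely contains an occupied site. Then
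$$\mathcal F_I(\nu)\le\psi|U|+(1-0.4\,\theta)JP(U)+J\,E_\nu\big[\tfrac12\theta\ell\operatorname{Fr}+\operatorname{Va}\big].$$

*Proof.* Write $P=P(U)$, and let $\hat U$ be $U$ with its holes filled. For $\xi\in\Omega$, let $\mathcal E$ be the event that $\hat U^{(1)}$ is vacant.

*Step 1: gluing.* Take $\zeta$ in the support of $\nu$, and take $\xi\notin\mathcal E$. Keep the states of $\zeta$ on $I$ and those of $\xi$ on $U^c$.

Each chain receives an even number of ports, because an even graph crosses the boundary of a finite set an even number of times. Apply the parity rule, using the side heights of Lemma 8. Fill the cells by Lemma 8 and the corner blocks by Lemma 6. In each chain, all strands other than short ones are then linked.

Every cycle of the new graph contains a linked strand, since otherwise it would be a cycle of $\zeta$ or of $\xi$. We claim that every chain is linked to an infinite path.

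For the outer chain, follow $\xi$ from an occupied site of $\hat U^{(1)}$ to infinity. Short strands of this chain enter and leave $\hat U$ immediately, so the path uses some port of the chain that is not on a short strand. Its part after the last such port is a ray in the new graph.

For the other chains, call a chain together with its component of $U^c$ a *territory*. Different territories are not adjacent. Follow $\zeta$ from an occupied site in a hole to infinity. Each passage between territories runs through $I$ and short strands of $\zeta$. It therefore survives in the new graph and joins linked strands of the two chains. The path ends in the outer territory, which proves the claim.

The switching rule now gives an element of $\Omega$ that equals $\zeta$ on $I$ and $\xi$ on $U^c$.

*Step 2: the cost.* A vacancy creates at most four disagreements. So the corridor contributes a factor at least $e^{-G(\zeta,\xi)}$ to the weight, where
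$$G=J\Big[\sum_{\text{cells}}\big(2|q_{\rm in}-q_{\rm out}|+4C_0\big)+\frac{4w^2P}{L}+\operatorname{Va}(\zeta)+\operatorname{Va}'(\xi)\Big]+CwP.$$
Here $q_{\rm in}$ and $q_{\rm out}$ are the fluxes of $\zeta$ and $\xi$ through the two gates of the cell. The quantity $\operatorname{Va}'$ counts the edges of $\partial U$ whose outer end is vacant. The last term pays for the powers of $z$.

Let $\zeta\sim\nu$ and $\xi\sim\mu$ be independent. Since $\mu$ is reflection invariant and $\ell$ is even, $q_{\rm out}$ has a symmetric law. By (8),
$$2E|q_{\rm in}-q_{\rm out}|=2E\max(|q_{\rm in}|,|q_{\rm out}|)\le\ell-\tfrac12\theta\ell\;\nu(\text{the inner gate is not frozen}).$$
Therefore
$$EG\le\Big(1-\frac\theta2+\frac{4C_0}\ell+\frac{4w^2}L+\eta+\frac{Cw}J\Big)JP+JE_\nu\big[\tfrac12\theta\ell\operatorname{Fr}+\operatorname{Va}\big].\tag{9}$$
In particular $EG\le CJP$.

*Step 3: comparison with the pressure.* Let $Z(U|\xi)$ be the normalising sum for the conditional law of $\mu_\Lambda$ on $U$, given the states of $\xi$ elsewhere. Its weights include all disagreements meeting $U$.

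Off $\mathcal E$, Step 1 and Gibbs' inequality give, as $\Lambda$ grows,
$$\log Z(U|\xi)\ge\mathcal F_I(\nu)-E_\nu G(\cdot,\xi)-o(1).$$
On $\mathcal E$, the configuration $\xi$ has at most $6P$ occupied sites in $U$. Its own weight then gives $\log Z(U|\xi)\ge-CJP$.

For an upper bound we argue as in Han's entropy inequality [8]. Order the sites of $\Lambda$. For each translate $A$ of $U$, the chain rule gives
$$H(\xi_A\mid\xi_{\Lambda\setminus A})\le\sum_{x\in A}H(\xi_x\mid\xi_y,\ y<x).$$
Each site lies in at most $|U|$ translates, so these conditional entropies sum to at most $|U|H(\mu_\Lambda)$. Away from $\partial\Lambda$, each site lies in exactly $|U|$ translates and each edge meets at least $|U|$ of them. The equality case of Gibbs' inequality thus gives
$$\sum_AE_{\mu_\Lambda}\log Z(A|\xi)\le|U|\log Z(\Lambda)+o(|\Lambda|),$$
where $A$ runs over the translates of $U$ contained in $\Lambda^{(1)}$.

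Put $\pi=\mu(\mathcal E)\le\eta$. Apply the lower bounds to every translate, divide by $|\Lambda|$, and pass to the limit. Since $G\ge0$, we obtain
$$(1-\pi)\big(\mathcal F_I(\nu)-\psi|U|\big)\le EG+C\eta JP+\pi\psi|U|.$$

Let $t$ be maximal with $\hat U^{(t)}\ne\emptyset$. Then $\hat U^{(1)}$ contains a square of side $r=2t-1\ge t+1$, and Lemma 10 gives $|U|\le6rP$. By Lemma 9, $\pi\psi|U|\le C(1+\eta J)P$. Hence
$$\mathcal F_I(\nu)\le\psi|U|+EG+C(1+\eta J)P.$$
Now insert (9). By the order in which the parameters were chosen, the error terms total at most $0.1\,\theta JP$. ∎

## 7. A Peierls bound

Put $\varepsilon=\theta/4$, $\tau=(1-\varepsilon)J$ and $R=\lceil8KJ\rceil$. Call a finite set *admissible* if each of its holes has diameter at least $R$.

A *contour* of $V$ is a connected component of the set of dual edges crossing $\partial V$. By the standard exponential bound on the number of connected sets, there is an absolute constant $a$ such that, for every edge $e$ and every $r\ge0$,
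$$\sum_\Gamma e^{-a|\Gamma|}\le e^{-r}.\tag{10}$$
Here $\Gamma$ runs over the connected sets of at least $r$ dual edges that cross or surround $e$.

We also use the following observation.

$(*)$ *If a simple dual cycle crosses only disagreements of some $\omega\in\Omega$, then its interior is a connected component of the vacant sites.*

This holds because no path of $\omega$ can cross the cycle.

**Proposition 12.** For every admissible $V$,
$$Y(V)\le e^{\psi|V|+\tau P(V)}\qquad\text{and}\qquad Z(V)\le e^{\psi|V|+(\tau+a+1)P(V)}.$$

*Proof.* We argue by induction on the volume, as in Pirogov–Sinai theory [9].

*Step 1: the first bound for all admissible subsets of an admissible set $W$ implies the second bound for $W$.*

Given $\omega\in\Omega_W$, remove from $W$ every component of its vacant sites that is adjacent to $W^c$. Call the remainder $W'$ the *core* of $\omega$. The core is admissible, and $\omega|_{W'}$ is counted by $Y(W')$. Every edge of $\partial W'\setminus\partial W$ is a disagreement, and there are at least $P(W')-P(W)$ such edges. Since $J\ge\tau+a$,
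$$Z(W)\le\sum_{W'}e^{-(\tau+a)(P(W')-P(W))}\,Y(W')\le e^{\psi|W|+(\tau+a)P(W)}\sum_{W'}e^{-aP(W')}.$$
By $(*)$, a contour of $W'$ that crosses no edge of $\partial W$ surrounds a removed component, and hence surrounds an edge of $\partial W$. By (10), the last sum is at most $e^{P(W)}$.

*Step 2: the boundary layer of a minimal counterexample.*

Suppose $V$ is an admissible set of least cardinality that violates the first bound. Then $V\neq\emptyset$. Put $P=P(V)$. Since $V$ has at most $P/R$ holes, Lemma 10 gives
$$P(V^{(t)})\le(1+1/J)P\qquad(0\le t\le K).\tag{11}$$
Let $M=V\setminus V^{(K)}$. Then $|M|\le12KP$ and $P(M)\le3P$. The set $V^{(K)}$ is admissible and smaller than $V$. So Step 1 and (11) give $Z(V^{(K)})\le e^{CP}Y(V)$.

Let $\nu$ be the law proportional to $\operatorname{wt}$ on the configurations counted by $Y(V)$, each extended in a fixed way to an element of $\Omega$. For every function $\Phi$ of the states in $M$, Jensen's inequality gives
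$$E_\nu\Phi\le CP+\log\sum_{\omega\in\Omega_M}\operatorname{wt}(\omega)e^{\Phi(\omega)}.$$
Take $\Phi=\alpha\operatorname{Rig}(M)$ and use (6). For large $K$ this gives
$$E_\nu\operatorname{Rig}(M)\le0.013\,KP.\tag{12}$$

Next take $\Phi$ to be $J$ times the number of disagreements inside $M$. This shows that their expected number is at most $CKP/J$. Every site of $M$ is joined within $M$, by a path of diameter at most $K$, to a site adjacent to $V^c$, and that site is occupied. So every vacant site of $M$ is within distance $K$ of a disagreement in $M$. Hence
$$E_\nu\operatorname{Vac}(M)\le o_J(1)\,P.\tag{13}$$

*Step 3: a random cut.*

Choose an integer $t\in[3L,K-3L]$ and a site $y\in\Lambda_L$ uniformly and independently. Let $U$ be the union of the blocks $x+[0,L)^2$ over $x\in V^{(t)}\cap(y+L\mathbb Z^2)$. Then add to $U$ each of its holes that is contained in $V$. This only removes boundary edges.

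We have $V^{(K)}\subset U^{(w)}\subset U\subset V$, and the $L$-neighbourhood of $\partial U$ lies in $M$.

Each remaining hole of $U$ meets $V^c$, while the ends of the edges of $\partial U$ lie in $V$. So the hole contains a site of $V$ adjacent to $V^c$, and this site is occupied. Every hole of a connected component $U_i$ of $U$ contains a hole of $U$. Thus Proposition 11 applies to each $U_i$.

Now use $\log Y(V)=\mathcal F_V(\nu)$, subadditivity of entropy, and $z\le1$. We get
$$\log Y(V)\le|M|\log7+\psi|V|+(1-0.4\,\theta)JP(U)+JE_\nu\big[\tfrac12\theta\ell\operatorname{Fr}+\operatorname{Va}\big],\tag{14}$$
where $\operatorname{Fr}$ and $\operatorname{Va}$ are summed over the components. We average (14) over $t$ and $y$.

Each edge of $\partial V^{(t)}$ lies on $L$ straight segments of length $L$. Such a segment joins two points of $y+L\mathbb Z^2$ with probability $L^{-2}$, and it then accounts for at most $L$ edges of $\partial U$. By (11), the mean of $P(U)$ is at most $(1+1/J)P$.

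Next fix a gate. For it to be an inner gate, one of its two perpendicular translates by $w$ must lie in $\partial U$ and be aligned with the cells. A given translate lies on a grid line with probability $1/L$, and is independently aligned with probability $1/\ell$. Given $y$, at most $L$ values of $t$ select exactly one of the two blocks beside it. There are at least $K/2$ values of $t$. So the expected number of cells with this inner gate is at most $4/(\ell K)$.

The box of an inner gate lies in $M$. By (7), (12) and (13), the mean of $\ell E_\nu\operatorname{Fr}$ is at most
$$\frac4K\big(4\cdot0.013\,K+o_J(1)\big)P\le\frac P4.$$
Finally, $\operatorname{Va}\le4\operatorname{Vac}(M)$. So (14) gives
$$\log Y(V)\le\psi|V|+\big(1-0.4\,\theta+\theta/8+o_J(1)\big)JP\le\psi|V|+\tau P.$$
The error term does not depend on $V$, so for large $J$ this is a contradiction. ∎

**Proposition 13.** For large $J$, $\psi=0$.

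*Proof.* Suppose $\psi>0$. Call a component of the vacant sites of $\Lambda$ a *cluster*. For $r\ge R$, let $V_r$ be obtained from $\Lambda$ by removing every cluster that is adjacent to $\Lambda^c$ or has diameter at least $r$.

The set $V_r$ is admissible, and all edges of $\partial V_r\setminus\partial\Lambda$ are disagreements. By Proposition 12,
$$\mu_\Lambda(V_r=V)\le\exp\big(-\psi|\Lambda\setminus V|-\varepsilon JP(V)+o(|\Lambda|)\big).$$
By $(*)$, every contour of $V_r$ either crosses an edge of $\partial\Lambda$ or has at least $r$ edges. For $\varepsilon J\ge a+1$, Jensen's inequality and (10) therefore give
$$E_{\mu_\Lambda}\big[\psi|\Lambda\setminus V_r|+P(V_r)\big]\le2e^{-r}|\Lambda|+o(|\Lambda|).$$

A cluster of diameter at most $r$ has volume at most $r$ times its perimeter. So for every $r'>R$,
$$\operatorname{Vac}(\Lambda)\le RD+\sum_{r=R}^{r'-1}rP(V_r)+|\Lambda\setminus V_{r'}|.$$
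Take expectations, let $\Lambda$ grow, and then let $r'\to\infty$. By (5) and $R\le9KJ$,
$$\eta\le o_J(1)+\sum_{r\ge R}2re^{-r}.$$
This is false for large $J$. ∎

## 8. Proof of Theorem 3

The parameters other than $J$ are now fixed absolute constants, and $c,C$ may depend on them. By Propositions 12 and 13,
$$Y(V)\le e^{(1-\varepsilon)JP(V)}\ \text{ if $V$ has no holes},\qquad Z(\Lambda_r)\le e^{4Jr}.\tag{15}$$
Give a walk or polygon with $N$ vertices the *reduced weight* $z^Ne^{-JP(\omega)}$. By (2), the total reduced weight of $n$-step polygons is $\tilde p_n=p_n(ze^{-\beta})^n$.

**Lower bound for polygons.** Since $\psi=0$ and $1-\eta\ge0.9$ is a subgradient, we have
$$\sum_{\omega\in\Omega_{\Lambda_r}}\operatorname{wt}(\omega)e^{tN}\ge e^{0.9\,tr^2}\qquad(t\ge0).$$
Take $t=20J/r$, so that the right side is $e^{18Jr}$. By (15), the terms with $N\le r^2/2$ contribute at most $e^{14Jr}$. Hence the configurations with $N>r^2/2$ have total weight at least $e^{-20Jr}$.

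Close these configurations by Lemma 5. By the pigeonhole principle, $\tilde p_k\ge e^{-CJr}$ for some $k\in(r^2/2,(r+4)^2]$.

For large even $n$, take $r=\lfloor\sqrt{n-4}\rfloor-4$. Then $4\le n-k\le2n/3$, and $\tilde p_n\ge\tilde p_k\tilde p_{n-k}$ by (1). Polygons of bounded length have reduced weight at least $e^{-CJ}$. Iterating gives
$$\tilde p_n\ge e^{-CJ\sqrt n}.\tag{16}$$

**Upper bounds for polygons and bridges.** Root a polygon at the origin by its lexicographically smallest vertex. Given a polygon or bridge $\omega$, let $V$ consist of its vertices and all sites that they separate from infinity. Then $V$ has no holes and has a single contour, which surrounds the origin. Also $P(V)\ge\max(\sqrt n,\operatorname{diam}\omega)$.

For a bridge, attach horizontal rays to its two ends. For a polygon, delete a top edge and attach two upward rays. For fixed $V$, either map is an injection into the configurations counted by $Y(V)$. So the total reduced weight for fixed $V$ is at most
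$$e^{-JP(V)}Y(V)\le e^{-\varepsilon JP(V)}.$$
Sum over contours. The $n$-step polygons, or bridges, of diameter at least $t$ have total reduced weight at most
$$e^{-cJ\max(\sqrt n,\,t)}.\tag{17}$$
Together, (16) and (17) show that $\kappa=\beta-\log z$. With (2), they give part 2 for polygons and the upper bound for bridges.

**Lower bounds for bridges and walks.** By (16) and (17), at least half of $p_k$ comes from polygons of diameter at most $C\sqrt k$. Delete a top edge of such a polygon, and extend both ends upwards by one step. Then attach horizontal tails to the left and right, each longer than the diameter. This produces a bridge and loses no contacts.

For a suitable even $k=n-O(\sqrt n)$ and fixed tail lengths, this is an injection into $n$-step bridges. Hence
$$c_n\ge b_n\ge e^{\kappa n-C\beta\sqrt n}.\tag{18}$$

**Upper bound for walks.** The endpoints of a walk may be buried, so we first cut the plane to expose them.

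Call a vertical dual line *light* if the two columns beside it contain at most $\sqrt n$ vertices of $\omega$. At most $4\sqrt n$ lines are not light. Cut $[-2n,2n]^2$ along the nearest light line on each side of each endpoint. Each endpoint then lies in a strip of width $O(\sqrt n)$.

At each endpoint choose an unused vertical edge. Cut its strip horizontally across this edge, and add the edge to the state of the endpoint. We obtain at most seven rectangles $Q_i$, each carrying an acyclic filling. Only $O(\sqrt n)$ occupied sites are next to a cut. There are polynomially many choices for the cuts, the endpoints and the added edges.

Let $V_i$ be the core of the configuration in $Q_i$, and put $k=\sum_iP(V_i)$. Then $k\ge\operatorname{diam}\omega$. No $V_i$ has a hole, and all but $O(\sqrt n)$ of the $k$ boundary edges are disagreements inside the rectangles. By (15), once all these data are fixed, the total reduced weight is at most $e^{CJ\sqrt n-\varepsilon Jk}$.

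Each component of each $V_i$ has a single contour and contains a vertex of $\omega$. Components visited consecutively by $\omega$ share a boundary edge. So the union of all the contours is connected, and it surrounds the origin. There are therefore at most $C^k$ choices for the family $(V_i)$.

Summing over $k$ and using (2), we obtain for all $t\ge0$
$$\sum_{\omega:\ \operatorname{diam}\omega\ge t}e^{\beta m(\omega)}\le\exp\big(\kappa n+C\beta\sqrt n-c\beta t\big).$$
Together with (18), the case $t=0$ gives part 3. Dividing by (18) gives part 1. ∎
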